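\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{natbib}
\usepackage{a4wide}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{A contraction theorem for the Boltzmann equation with hard potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tanaka proved that the spatially homogeneous Boltzmann equation for Maxwell
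molecules does not increase the Wasserstein distance between two solutions.
We prove a counterpart for hard potentials, where the collision rate is
proportional to $|v-w|^\gamma$ with $0<\gamma\le1$. Any two measure solutions
with the same mass, momentum and finite energy approach each other
monotonically in the homogeneous Sobolev norm of order $-(7-\gamma)/2$, at an
exponential rate proportional to their mean collision frequency. The angular
kernel has to satisfy one monotonicity condition. We verify it for the exact
kernels, without cutoff, of all inverse power laws harder than Maxwell's.
No entropy, regularity or higher moment is used.
\end{abstract}

\maketitle

\section{Introduction}

When the collision rate of a kinetic equation does not depend on the
velocities, its long-time behavior can be read off from a contractive
probability metric. \citet{Tanaka} proved that the Boltzmann equation for
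Maxwell molecules is non-expansive in the quadratic Wasserstein distance.
Fourier-based metrics with the same property were found by \citet{GTW} and
\citet{TV}, and the method has since been carried to many dissipative
models, see \citet{CT}. For one-dimensional collisions $v'=Lv+Rw$,
\citet{BLM} represented the solution as a randomly weighted sum of independent
variables and derived a central limit theorem. They also obtained
Wasserstein estimates whose rate is a value of the function
\begin{equation}\label{eq.S}
 \mathcal S(s)=\mathbb E[L^s+R^s]-1 .
\end{equation}

All these arguments need a constant collision rate, and among the inverse
power laws only the potential $|x|^{-4}$ has one. For the harder potentials
$|x|^{-n}$, $n>4$, the rate is proportional to $|v-w|^\gamma$ with
$\gamma=1-4/n$, and the theory has followed other routes. With angular cutoff,
exponential convergence to equilibrium was proved by \citet{Mouhot} and
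\citet{LM2}, and time-uniform stability estimates are due to \citet{MM} and
\citet{LM2}. Without cutoff, exponential convergence was proved by
\citet{Tristani}. These proofs combine entropy production, regularity and the
spectral gap near equilibrium. The distance between two arbitrary solutions
without cutoff was estimated by \citet{DM} for data with Sobolev regularity,
by \citet{FM} for data with an exponential moment, and by \citet{Hey} for data
with a large polynomial moment. Their bounds grow with time. We know of no
published metric that the flow of a hard-potential gas contracts.

This paper provides such a metric. We consider probability measures $f_t$ on
$\R^3$ that solve
\begin{equation}\label{eq.B}
 \frac{d}{dt}\int\varphi\,df_t
 =\frac12\iint|v-w|^\gamma\,\cA\varphi(v,w)\,f_t(dv)f_t(dw),
\end{equation}
where $0<\gamma\le1$,
\[
 \cA\varphi(v,w)=\int_{\Sp}b(\cos\theta)
 \big[\varphi(v')+\varphi(w')-\varphi(v)-\varphi(w)\big]\,d\sigma ,
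\]
\[
 v'=\frac{v+w}2+\frac{|v-w|}2\,\sigma,\qquad
 w'=\frac{v+w}2-\frac{|v-w|}2\,\sigma ,
\]
and $\theta$ is the angle between $v-w$ and $\sigma$. The distance is
\begin{equation}\label{eq.D}
 \cD(f,g)^2=c_\gamma\int_{\R^3}
 \frac{|\hat f(\xi)-\hat g(\xi)|^2}{|\xi|^{7-\gamma}}\,d\xi ,
\end{equation}
where $\hat f$ is the characteristic function of $f$. With the normalization
$c_\gamma$ chosen below, $\cD(f,g)^2=\iint|v-y|^{4-\gamma}(f-g)(dv)(f-g)(dy)$
whenever $f$ and $g$ have the same mean and finite moments of order
$4-\gamma$. For the inverse power laws, Theorem \ref{thm.main} and
Proposition \ref{prop.ipl} say the following.

\medskip
{\it Let the collision kernel be that of the potential $|x|^{-n}$, $n>4$,
without cutoff. There is $\kappa>0$, depending only on the kernel, such that
any two conservative solutions with the same momentum and the same finite
energy satisfy
\[
 \frac{d}{dt}\,\cD(f_t,g_t)\le
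 -\kappa\,\big(\Lambda(f_t)+\Lambda(g_t)\big)\,\cD(f_t,g_t),
 \qquad \Lambda(f):=\iint|v-w|^\gamma f(dv)f(dw).
\]}
\medskip

Uniqueness, time-uniform stability with constant one and exponential
convergence to equilibrium follow at once, for all initial measures of finite
energy.

The proof starts from the observation that $f\otimes f-g\otimes g$ is the
symmetrized product of $f-g$ and $(f+g)/2$. It is therefore enough to study
collisions of $f-g$ with a single particle at rest. The resulting quadratic
form is rotation invariant and homogeneous, so it is diagonalized by spherical
harmonics and the Mellin transform. Its symbol is a product of two factors.
One is a quotient of Gamma functions that comes from the metric. The other is
the analogue of $-\mathcal S(s)$ for each spherical harmonic, evaluated at
complex $s$. Neither factor has positive real part in general. We show that
their product does when the exponent in \eqref{eq.D} is $7-\gamma$.

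Several ingredients are classical. The second factor is the eigenvalue
function of the linearized Maxwell operator, see \citet{Bob}. Distances built
from powers of $|v-y|$ go back to \citet{Sch}, and negative Sobolev norms were
used for Boltzmann processes by \citet{MM}. Proving positivity of a
homogeneous form through its Mellin symbol is a standard device for
Hardy-type inequalities, see \citet{Herbst} and \citet{Eil}.

Section \ref{sct.prelim} introduces the class of kernels, gives examples and
computes the time derivative of $\cD^2$. The results are stated in Section
\ref{sct.results} and proved in Section \ref{sct.proofs}.

\section{Examples and preliminary results}\label{sct.prelim}

We write
\[
 p=4-\gamma\in[3,4),\qquad \beta=\frac{p+3}2=\frac{7-\gamma}2 .
\]
Positive constants $c,C$ depend only on $\gamma$ and $b$ unless stated
otherwise. For $0<r<1$ put
\[
 \Pi(r)=8\pi\,r^{3-\gamma}\big[b(1-2r^2)+b(2r^2-1)\big].
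\]
A change of variables gives
\begin{equation}\label{eq.Pi}
 \int_{\Sp}b(\cos\theta)\big[F(\sin\tfrac\theta2)+F(\cos\tfrac\theta2)\big]d\sigma
 =\int_0^1F(r)\,r^{\gamma-2}\,\Pi(r)\,dr .
\end{equation}

\begin{definition}
A measurable kernel $b\ge0$ is \emph{admissible} if $\Pi$ is finite,
non-decreasing and not identically zero on $(0,1)$.
\end{definition}

From now on $b$ is admissible. The bracket in the definition of $\Pi$ is
invariant under $r\mapsto\sqrt{1-r^2}$, which forces $\Pi(1/2)>0$. With
$\epsilon=\min(\sin\frac\theta2,\cos\frac\theta2)$, formula \eqref{eq.Pi} shows
that
\begin{equation}\label{eq.int}
 \int_{\Sp}b\,\epsilon^{a}\,d\sigma<\infty\qquad\text{for all }a>1-\gamma .
\end{equation}
The points $v,v',w,w'$ are the vertices of a rectangle with sides
$|v-w|\sin\frac\theta2$ and $|v-w|\cos\frac\theta2$. Hence
\begin{equation}\label{eq.rect}
 |\varphi(v')+\varphi(w')-\varphi(v)-\varphi(w)|\le
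 \epsilon\,\min\big\{2|v-w|\sup|\nabla\varphi|,\ |v-w|^2\sup\|D^2\varphi\|\big\},
\end{equation}
with suprema over the ball of diameter $[v,w]$. In particular the integral
$\cA\varphi$ converges absolutely for locally Lipschitz $\varphi$.

For $T>0$ let $\cP_T$ be the set of probability measures on $\R^3$ with mean
zero and $\int|v|^2df=3T$. A \emph{solution in $\cP_T$} is a weakly continuous
curve $(f_t)_{t\ge0}$ in $\cP_T$ that satisfies the time-integrated form of
\eqref{eq.B} for all $\varphi\in C_b^2$. By Galilean invariance, the zero mean
is no restriction. Theorem 1.3(a) of \citet{LM1} provides a solution for every
$f_0\in\cP_T$ if
$\int_0^\pi b(\cos\theta)\sin^3\theta\,(1+|\log\sin\theta|)\,d\theta<\infty$,
and this holds by \eqref{eq.int}. The centered Maxwellian $M_T$ with
covariance $T\,\mathrm{Id}$ is a stationary solution.

\subsection{Examples}

\subsubsection*{Model kernels}
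For $b(\cos\theta)=(\sin\frac\theta2)^{-2-\nu}$ one finds
\[
 \Pi(r)/8\pi=r^{1-\gamma-\nu}+r^{3-\gamma}(1-r^2)^{-1-\nu/2}.
\]
This kernel is admissible for $-2\le\nu\le1-\gamma$. The case $\nu=-2$ gives
the variable hard spheres, and the cases $\nu\ge0$ have no cutoff. Positive
linear combinations of admissible kernels are admissible.

\subsubsection*{Inverse power laws}
The repulsive potential $|x|^{-n}$ leads to $\gamma=1-4/n$ and to a kernel $b$
with an angular singularity of order $\nu=2/n$. This kernel is known only
implicitly, through the deflection integral recalled in Section \ref{sct.ipl}.

\begin{proposition}\label{prop.ipl}
For every $n>4$, the exact collision kernel of the potential $|x|^{-n}$ is
admissible.
\end{proposition}

\subsection{The distance and its time derivative}

Let $\cM$ be the space of finite signed measures $\eta$ on $\R^3$ with
$\int|v|^2d|\eta|<\infty$. Let $\cM_0$ be the subspace on which the integrals
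of $1$, $v$ and $|v|^2$ vanish. It is translation invariant and contains
$f-g$ for all $f,g\in\cP_T$.

Put $\mathfrak g(x)=\cos x-1+x^2/2\ge0$. Since $2<p<4$, we can fix
$c_\gamma>0$ by requiring
$c_\gamma\int\mathfrak g(\xi\cdot v)|\xi|^{-2\beta}d\xi=|v|^p$. Let
$E_\xi(v)=e^{i\xi\cdot v}-1-i\xi\cdot v$. With $x=\xi\cdot v$ and
$x'=\xi\cdot y$,
\[
 \re E_\xi(v)\overline{E_\xi(y)}
 =\mathfrak g(x-x')-\mathfrak g(x)-\mathfrak g(x')
  +x'\mathfrak g'(x)+x\mathfrak g'(x'),
\]
and the imaginary part is odd in $\xi$. Therefore
\begin{equation}\label{eq.K}
\begin{split}
 \cK(v,y)&:=c_\gamma\int E_\xi(v)\overline{E_\xi(y)}\,|\xi|^{-2\beta}d\xi\\
 &=|v-y|^p-|v|^p-|y|^p+p\big(|v|^{p-2}+|y|^{p-2}\big)\,v\cdot y .
\end{split}
\end{equation}
The kernel $\cK$ is positive semi-definite and
$|\cK(v,y)|\le C|v|^{p/2}|y|^{p/2}$. It defines on $\cM$ the seminorm
\[
 \|\eta\|^2=\iint\cK\,d\eta\,d\eta
 =c_\gamma\int\Big|\int E_\xi\,d\eta\Big|^2|\xi|^{-2\beta}d\xi .
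\]
On $\cM_0$ this is a norm, invariant under translations and rotations, and
$\cD(f,g)=\|f-g\|$. The distance $\cD$ is bounded on $\cP_T$ and controls the
Wasserstein distance of order one:
\begin{equation}\label{eq.W1}
 W_1(f,g)\le C_T\,\cD(f,g)^{2/(10-\gamma)}\qquad(f,g\in\cP_T).
\end{equation}
To see this, take a $1$-Lipschitz function vanishing at the origin, cut it
off at radius $R$ and mollify it at scale $1/R$. This changes its integral
against $f-g$ by at most $C_T/R$, and the new function has $\dot H^\beta$ norm
at most $CR^{\beta+1/2}$. Optimizing in $R$ gives \eqref{eq.W1}.

Taylor's formula, applied separately for $|y|\le|v|/2$ and $|y|>|v|/2$, gives
$|\nabla_v\cK(v,y)|\le C|v|^{1-\gamma}|y|^2$. By \eqref{eq.rect}, the form
\begin{equation}\label{eq.Q}
 \cQ(h):=-\iint|v|^\gamma\,\cA[\cK(\cdot,y)](v,0)\,h(dv)h(dy)
\end{equation}
thus has a kernel bounded by $C|v|^2|y|^2$, and it is defined on all of $\cM$.
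Denote by $h^w$ the image of $h$ under $v\mapsto v-w$.

\begin{proposition}[Dissipation identity]\label{prop.id}
Let $f_t,g_t$ be solutions in $\cP_T$, and set $h_t=f_t-g_t$,
$m_t=(f_t+g_t)/2$. Then $t\mapsto\|h_t\|^2$ is Lipschitz continuous, and for
almost every $t$
\[
 \frac d{dt}\|h_t\|^2=-2\int\cQ(h_t^w)\,m_t(dw).
\]
\end{proposition}

\begin{proof}
Let $e_\xi(v)=e^{i\xi\cdot v}$. We have
$f\otimes f-g\otimes g=h\otimes m+m\otimes h$, and $\cA e_\xi(v,w)$ is
symmetric in $v,w$. Hence
\[
 \partial_t\hat h_t(\xi)=\iint|v-w|^\gamma\cA e_\xi(v,w)\,h_t(dv)m_t(dw).
\]
With $x=|\xi||v-w|$, \eqref{eq.int} and \eqref{eq.rect} give
$\int b\,|e_\xi(v')+e_\xi(w')-e_\xi(v)-e_\xi(w)|\,d\sigma
\le C\min(x^2,x^{1-\gamma/2})$. Moreover $|\hat h_t(\xi)|\le3T|\xi|^2$ and
\[
 |v-w|^\gamma\int|\xi|^2\min(x^2,x^{1-\gamma/2})\,|\xi|^{-2\beta}d\xi=C|v-w|^2 .
\]
So $\int|\hat h_t|\,|\partial_t\hat h_t|\,|\xi|^{-2\beta}d\xi$ is bounded
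uniformly in $t$, and we may differentiate under the integral and apply
Fubini's theorem. Since $\cA$ annihilates affine functions,
\[
 \overline{\hat h_t(\xi)}\,\cA e_\xi(v,w)
 =\cA E_\xi(v-w,0)\int\overline{E_\xi(y)}\,h_t^w(dy).
\]
Integration in $\xi$ and \eqref{eq.K} yield the claim.
\end{proof}

\section{Contraction results}\label{sct.results}

\subsection{Contraction between arbitrary solutions}

The main result is the following.

\begin{theorem}\label{thm.main}
Let $0<\gamma\le1$ and let $b$ be admissible. There is
$\kappa=\kappa(\gamma,b)>0$ such that, for every $T>0$, any two solutions
$f_t,g_t$ in $\cP_T$ satisfy
\[
 \cD(f_t,g_t)\le\cD(f_s,g_s)\,
 \exp\Big(-\kappa\int_s^t\big[\Lambda(f_u)+\Lambda(g_u)\big]du\Big)
 \qquad(0\le s\le t).
\]
\end{theorem}

It rests on an inequality that involves neither time nor the solutions.

\begin{theorem}\label{thm.Q}
Let $0<\gamma\le1$ and let $b$ be admissible. Then $\cQ\ge0$ on $\cM_0$, and
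there is $c_0=c_0(\gamma,b)>0$ such that
\[
 \cQ(h^{w_1})+\cQ(h^{w_2})\ge c_0\,|w_1-w_2|^\gamma\,\|h\|^2
 \qquad(h\in\cM_0,\ w_1,w_2\in\R^3).
\]
\end{theorem}

\subsection{Stability and convergence to equilibrium}

Note that $\Lambda(M_T)=\Lambda(M_1)\,T^{\gamma/2}$.

\begin{corollary}\label{cor}
Under the hypotheses of Theorem \ref{thm.main}, let
$\kappa_T=\kappa\Lambda(M_T)$.
\begin{enumerate}
\item Each $f_0\in\cP_T$ gives rise to exactly one solution in $\cP_T$.
\item This solution satisfies $\cD(f_t,M_T)\le e^{-\kappa_Tt}\,\cD(f_0,M_T)$.
\item There is $t_0=t_0(\gamma,b,T)$ such that any two solutions in $\cP_T$
satisfy
\[
 \cD(f_t,g_t)\le e^{-\kappa_T(t-t_0)_+}\,\cD(f_0,g_0)\qquad(t\ge0).
\]
\end{enumerate}
\end{corollary}

\begin{remark}
Equality of the energies is needed in Theorem \ref{thm.main}, since
Maxwellians of different temperatures are both stationary. The constant
$\kappa$ from the proof is not claimed to be optimal. Nothing is asserted for
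soft potentials, or for angular singularities of order larger than
$1-\gamma$.
\end{remark}

\section{Proofs}\label{sct.proofs}

Throughout, $P_l$ is the Legendre polynomial of degree $l$, and
$\hat v=v/|v|$ for a vector $v\ne0$.

\subsection{Mellin expansion of the metric and of the collision operator}

Define
\[
 k_l(s)=\frac{\Gamma(\frac{l-s}2)\,\Gamma(\frac{l+s-p}2)}
 {\Gamma(\frac{l+s+3}2)\,\Gamma(\frac{l+3+p-s}2)},
 \qquad
 C_p=\frac{\Gamma(\frac32)\,\Gamma(\beta)}{2\,\Gamma(-\frac p2)}>0 .
\]
These functions have no poles in the strip $2-\gamma<\re s<2$. By Stirling's
formula,
\begin{equation}\label{eq.stir}
 |k_l(s)|\le C(1+l+|\im s|)^{-2\beta}
\end{equation}
on each vertical line in the strip, with $C$ depending on the line.

\begin{lemma}\label{lem.mellin}
For $2-\gamma<\varsigma<2$ and $v,y\neq0$,
\begin{equation}\label{eq.mellin}
 \cK(v,y)=\frac{C_p}{2\pi}\sum_{l\ge0}(2l+1)P_l(\hat v\cdot\hat y)
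 \int_\R k_l(s)\,|v|^s|y|^{p-s}\,d\tau,\qquad s=\varsigma+i\tau .
\end{equation}
\end{lemma}

\begin{proof}
By continuity and the symmetry $k_l(p-s)=k_l(s)$, we may assume that $|y|=1$
and $|v|=\varrho<1$. In that case the expansion of \citet{Sack} reads
\[
 |v-y|^p=\sum_{l\ge0}(2l+1)P_l(\hat v\cdot\hat y)\,
 \frac{(-p/2)_l}{(3/2)_l}\,\varrho^l\,
 {}_2F_1\big(l-\tfrac p2,-\tfrac{p+1}2;l+\tfrac32;\varrho^2\big).
\]
Close the contour in \eqref{eq.mellin} to the right. The pole $s=l+2j$ of
$\Gamma(\frac{l-s}2)$ contributes
\[
 2C_p\,\frac{(-1)^j}{j!}\,
 \frac{\Gamma(l+j-\frac p2)}{\Gamma(l+j+\frac32)\,\Gamma(\beta-j)}\,
 \varrho^{l+2j}
\]
to the coefficient of $(2l+1)P_l$. This is the $j$-th term of Sack's
coefficient. Only two of these poles lie to the left of the contour, namely
$s=0$ for $l=0$ and $s=1$ for $l=1$. So the terms $1-p\,v\cdot y$ are omitted.
The factor $\Gamma(\frac{l+s-p}2)$ has two poles to the right of the contour,
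namely $s=p$ for $l=0$ and $s=p-1$ for $l=1$. They contribute
$-|v|^p+p|v|^{p-2}v\cdot y$. The total is \eqref{eq.K}.
\end{proof}

Next let $e_{s,l}(v)=|v|^sP_l(\hat v\cdot\hat y)$, where $1\le\re s\le2$. By
Bernstein's inequality for trigonometric polynomials,
$|\nabla e_{s,l}(v)|\le(|s|+l)|v|^{\re s-1}$. If $w=0$, then
$|v'|/|v|=\hat v'\cdot\hat v=\cos\frac\theta2$ and
$|w'|/|v|=\hat w'\cdot\hat v=\sin\frac\theta2$. Average over the azimuth with
the addition theorem, write $1=\sin^2\frac\theta2+\cos^2\frac\theta2$, and use
\eqref{eq.Pi}. This gives
\begin{equation}\label{eq.lambda}
 \cA e_{s,l}(v,0)=-\lambda_l(s)\,e_{s,l}(v),\qquad
 \lambda_l(s)=\int_0^1\big[r^2-r^sP_l(r)\big]r^{\gamma-2}\Pi(r)\,dr .
\end{equation}
The function $\lambda_l$ is holomorphic for $\re s>1-\gamma$. By
\eqref{eq.rect}, $|\lambda_l(s)|\le C(1+l+|\im s|)$ for $1\le\re s\le2$.
Observe that $-\lambda_0$ is the function \eqref{eq.S} for
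$(L,R)=(\cos\frac\theta2,\sin\frac\theta2)$, with the expectation replaced by
integration against $b\,d\sigma$.

The next two subsections prove the central estimate.

\begin{proposition}\label{prop.symbol}
For all $l\ge0$ and $\tau\ne0$,
\[
 \re\big[k_l(s)\lambda_l(s)\big]\ge c\,(1+l+|\tau|)^{-2\beta},
 \qquad s=2-\gamma+i\tau .
\]
\end{proposition}

\subsection{An inequality for Legendre polynomials}

Fix $\tau>0$ and set
\[
 \delta_j=\arg(j+i\tau)-\arg(j+1+i\tau)\quad(j\ge0),\qquad
 \omega_l=\delta_{l-2}+\delta_l+\delta_{l+2}\quad(l\ge2).
\]
For $j\ge1$,
\begin{equation}\label{eq.delta}
 0<\delta_j\le\tan\delta_j=\frac{\tau}{j(j+1)+\tau^2}
 \le\min\Big\{\frac1\tau,\frac1{2\sqrt{j(j+1)}}\Big\}.
\end{equation}
Consequently
\begin{equation}\label{eq.om3}
 \omega_l\le\min\{3/\tau,\ 0.6\},\qquad\cos\omega_l\ge0.82\qquad(l\ge3).
\end{equation}
For $l=2$ put $N=\prod_{j=1}^5|j+i\tau|$. Then
\begin{equation}\label{eq.om2}
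\begin{split}
 Ne^{-i\omega_2}&=-i(1+i\tau)(3+i\tau)(5+i\tau)(2-i\tau)(4-i\tau)\\
 &=\tau(94+23\tau^2+\tau^4)-i(120+51\tau^2+3\tau^4).
\end{split}
\end{equation}
Hence $\omega_2<\pi/2$ and $\cot\omega_2\ge\tau/3$, so that
\begin{equation}\label{eq.cos2}
 \cos\omega_2\ge\tau/\sqrt{9+\tau^2}\ge e^{-3/\tau}.
\end{equation}

\begin{lemma}\label{lem.J}
Let $l\ge2$ and $0\le\omega\le\omega_l$. With $y=-\log r$, define
\[
 u(r)=r\cos\omega-P_l(r)\cos(\omega+\tau y),\qquad J(\rho)=\int_\rho^1u(r)\,dr .
\]
Then $J(\rho)\ge0$ for $0\le\rho\le1$. For $0\le\rho\le1/2$ one has
$J(\rho)\ge c\cos\omega$ with an absolute constant $c>0$.
\end{lemma}

\begin{proof}
We shall use repeatedly that
\begin{equation}\label{eq.obs}
 \cos(\omega+\tau y)\le\cos\omega\qquad\text{if }0\le\tau y\le2\pi-2\omega .
\end{equation}

\emph{Step 1: $l\ge3$.} Let $\rho\le0.7$. Then
$(1+\rho)\sqrt{1-\rho}\ge0.93$. Since $\int_0^1P_l^2\,dr\le1/7$, the
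Cauchy--Schwarz inequality and \eqref{eq.om3} give
\[
 J(\rho)\ge0.41(1-\rho^2)-\sqrt{(1-\rho)/7}\ge0.003\sqrt{1-\rho}.
\]
It remains to show that $u\ge0$ on $[0.7,1]$. On this interval
\begin{equation}\label{eq.Pl}
 -\tfrac12\le P_l(r)\le\tfrac12r(1+r).
\end{equation}
For the lower bound, take three unit vectors $x_i$ with mutual inner products
$r$. By the addition theorem, $3+6P_l(r)=\sum_{i,j}P_l(x_i\cdot x_j)\ge0$. For
the upper bound, note that $P_3(r)\le r^3$. If $l\ge4$, Laplace's integral
gives
\[
 |P_l(r)|\le\frac1\pi\int_0^\pi\big(1-(1-r^2)\sin^2\phi\big)^2d\phi
 =r^2+\tfrac38(1-r^2)^2 .
\]
This is at most $\frac12r(1+r)$, because $3(1-r)(1+r)^2\le4r$ on $[0.7,1]$.

If $P_l(r)\le0$, then $u(r)\ge0.82r-\frac12>0$. If $P_l(r)>0$ and
$\tau y\le2\pi-2\omega$, then $u(r)\ge0$ by \eqref{eq.obs} and \eqref{eq.Pl}.
In the remaining case $y\ge5/\tau\ge5\omega/3$, and so
\[
 P_l(r)/r\le\tfrac12\big(1+e^{-5\omega/3}\big)\le\cos\omega .
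\]
The last inequality compares a convex with a concave function and holds at
$\omega=0$ and at $\omega=0.6$. Hence again $u(r)\ge0$.

\emph{Step 2: $l=2$ and $\rho\ge r_0:=1/\sqrt3$.} On $[r_0,1]$ we have
$0\le P_2(r)\le r^3$. If $\tau y\le2\pi-2\omega$, then
$u(r)\ge(r-r^3)\cos\omega$. Otherwise $r\le e^{-\pi/\tau}\le\cos\omega$ by
\eqref{eq.cos2}. In both cases $u(r)\ge r(1-r)\cos\omega$. Thus $J\ge0$ on
$[r_0,1]$, and $J(r_0)\ge c\cos\omega$.

It remains to prove $J(\rho)\ge c\cos\omega$ for $l=2$ and $\rho\le r_0$. Both
sides are real-linear in $e^{i\omega}$, which is a non-negative combination of
$1$ and $e^{i\omega_2}$. So it suffices to treat $\omega=0$ and
$\omega=\omega_2$.

\emph{Step 3: $l=2$, $\rho\le r_0$ and $\cos\omega\ge4/5$.} Here
$\int_\rho^1|P_2|\,dr=\frac2{3\sqrt3}-\frac12\rho(1-\rho^2)$. Therefore
\[
 J(\rho)\ge\tfrac12\big(\tfrac45+\rho\big)(1-\rho^2)-\tfrac2{3\sqrt3}
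 \ge\tfrac25-\tfrac2{3\sqrt3}>0.015 .
\]

\emph{Step 4: $l=2$, $\rho\le r_0$, $\omega=\omega_2$ and $\cos\omega<4/5$.}
By \eqref{eq.cos2}, $\tau<4$. We first compute $J(0)$. From
\[
 \int_0^1\big(r-r^{i\tau}P_2(r)\big)dr=\frac{3-\tau^2+2i\tau}{2(1+i\tau)(3+i\tau)}
\]
and \eqref{eq.om2} we get
\[
 J(0)=\frac{\tau(14+21\tau^2+\tau^4)}{2N}\ge\frac{\cos\omega}{14}.
\]
The inequality of arithmetic and geometric means gives
$N\le\sqrt{1+\tau^2}\,(10+\tau^2)(17+\tau^2)$. Expanding shows that
$(14+21\tau^2+\tau^4)(\tau^2+8)\ge(\tau^2+\frac12)(10+\tau^2)(17+\tau^2)$.
Also $\tau^2+\frac12\ge\tau\sqrt{1+\tau^2}$. Hence
\begin{equation}\label{eq.J0}
 J(0)\ge\frac{\tau^2}{2(\tau^2+8)} .
\end{equation}

On $(0,r_0)$ we have $u=r\cos\omega+|P_2|\cos(\omega+\tau y)$, and $|P_2|$
decreases from $1/2$ to $0$. Let $r_1=e^{-(\pi-\omega)/\tau}$. For
$r_1\le r<r_0$ we have $\omega+\tau y\le\pi$, so $u/|P_2|$ is increasing there.
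Thus, if $r_1<r_0$, the minimum of $J$ on $[r_1,r_0]$ is attained at an
endpoint. In view of Step 2, we only have to consider
$\rho\le\min(r_0,r_1)$.

For such $\rho$, the second mean value theorem gives a point $\rho'\le\rho$
with $\int_0^\rho|P_2|\cos(\omega+\tau y)\,dr=\frac12\Theta(\rho')$, where
\[
 \Theta(r)=\int_0^r\cos(\omega-\tau\log x)\,dx
 =\frac{r\,[\cos(\omega+\tau y)-\tau\sin(\omega+\tau y)]}{1+\tau^2}.
\]
Since $\Theta'(r_1)=-1$, the maximum of $\Theta$ on $[0,r_1]$ is attained at
$0$ or at an interior point where $\cos(\omega+\tau y)=0$. At such a point
$\omega+\tau y\ge3\pi/2$, so $r\le e^{-\pi/\tau}$ and
$|\Theta|=\tau r/(1+\tau^2)\le\frac12e^{-\pi/\tau}$. Also
$r_1^2\le e^{-\pi/\tau}$. Therefore
\[
 \int_0^\rho u\,dr\le\tfrac12r_1^2\cos\omega+\tfrac14e^{-\pi/\tau}
 \le0.65\,e^{-\pi/\tau}.
\]
By \eqref{eq.J0}, the ratio of the right-hand side to $J(0)$ is at most
$1.3(1+8x^2)e^{-\pi x}$, where $x=1/\tau>1/4$. This function of $x$ is
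decreasing, because $16x/(1+8x^2)\le2\sqrt2<\pi$, and it is below $0.9$ at
$x=1/4$. So $J(\rho)\ge J(0)/10\ge\cos\omega/140$.
\end{proof}

\subsection{Positivity of the symbol (Proposition \ref{prop.symbol})}

By complex conjugation we may assume $\tau>0$. Put $s=2-\gamma+i\tau$,
$a=\gamma/2$ and $t=\tau/2$.

\emph{Reduction to indicator functions.} Since $\Pi$ is non-decreasing, there
is a non-negative measure $d\Pi$ on $[0,1)$ with $\Pi(r)=d\Pi([0,r])$ for
almost every $r$, and $d\Pi([0,1/2])>0$. By \eqref{eq.lambda} and Fubini's
theorem,
\[
 \lambda_l(s)=\int_{[0,1)}I_l(\rho)\,d\Pi(\rho),\qquad
 I_l(\rho)=\int_\rho^1\big[r^\gamma-r^{i\tau}P_l(r)\big]dr .
\]
It therefore suffices to prove that
\begin{equation}\label{eq.goal}
 \re[k_l(s)I_l(\rho)]\ge0\quad(\rho<1),\qquad
 \re[k_l(s)I_l(\rho)]\ge c\,(1+l+\tau)^{-2\beta}\quad(\rho\le\tfrac12).
\end{equation}

\emph{The phase of the Gamma factors.} For $x\ge0$, an integer $n\ge1$ and
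$x'=x+n+\frac12$, let
\[
 G(x,x')=\frac{\Gamma(x+a-it)\,\Gamma(x+it)}{\Gamma(x'-a+it)\,\Gamma(x'-it)} .
\]
Then $G=|G|e^{-i\Omega}$ with
\[
 \Omega=\int_0^a\big[\im\psi(x+z+it)-\im\psi(x'-z+it)\big]dz ,
\]
where $\psi=\Gamma'/\Gamma$. The function
$\im\psi(x+it)=\sum_{j\ge0}t/((x+j)^2+t^2)$ decreases in $x\ge0$, so the
integrand is non-negative for $0\le z\le\frac12$. Hence $\Omega$ is at most its
value for $a=\frac12$, where the series telescopes:
\begin{equation}\label{eq.phase}
 0\le\Omega\le\sum_{j=0}^{n-1}\int_0^{1/2}\frac{t\,dz}{(x+j+z)^2+t^2}
 =\sum_{j=0}^{n-1}\delta_{2x+2j}.
\end{equation}

\emph{The modes $l\ge2$.} Here $k_l(s)=G(\frac l2-1,\frac{l+5}2)$, which
corresponds to $n=3$. So $k_l(s)=|k_l(s)|e^{-i\omega}$ with
$0\le\omega\le\omega_l$. Since $r^\gamma\ge r$ and $\cos\omega\ge0$,
\[
 \re[k_l(s)I_l(\rho)]\ge|k_l(s)|\,J(\rho),
\]
with $J$ as in Lemma \ref{lem.J}. Stirling's formula gives
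$|k_l(s)|\ge c(1+l+\tau)^{-2\beta}$ for $l\ge3$. For $l=2$, the factor
$\Gamma(it)$ gives $|k_2(s)|\ge c(1+1/\tau)(1+\tau)^{-2\beta}$. Now
\eqref{eq.goal} follows from Lemma \ref{lem.J}, \eqref{eq.om3} and
\eqref{eq.cos2}.

\emph{The modes $l=0,1$.} Put $z=l+i\tau$ and $Y=-\log\rho\in(0,\infty]$. Let
\[
 \Phi(y)=e^{\gamma y}\int_y^Ye^{-(1+\gamma)x}dx,\qquad
 \chi(y)=-\Phi'(y)=\frac{e^{-y}+\gamma\rho^{1+\gamma}e^{\gamma y}}{1+\gamma}.
\]
Since $P_l(r)=r^l$, Fubini's theorem and an integration by parts give
\[
 I_l(\rho)=\int_0^Ye^{-(1+\gamma)y}\big(1-e^{-(z-\gamma)y}\big)dy
 =(z-\gamma)\int_0^Ye^{-zy}\Phi(y)\,dy=\frac{z-\gamma}z\,Z_l ,
\]
where $Z_l=\int_0^Y(1-e^{-zy})\chi(y)\,dy$. On $(0,Y)$ the function $\chi$ is
non-increasing, because $\gamma\le1$ and $\rho e^y\le1$, and
$\chi\ge\frac12e^{-y}$. It follows that
\[
 \im Z_l=\int_0^Ye^{-ly}\chi(y)\sin(\tau y)\,dy\ge0,\qquad \re Z_l\ge0 .
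\]
If $\rho\le\frac12$, then moreover $\re Z_0\ge c\min(1,\tau^2)$ and
$\re Z_1\ge c$.

The functional equation of $\Gamma$ yields
\[
 k_0I_0=\frac{16}{\tau^2}\,R_0Z_0,\quad R_0=\frac{G(1,\frac52)}{s\,(2-i\tau)},
 \qquad
 k_1I_1=\frac4{1+\tau^2}\,R_1Z_1,\quad R_1=G(\tfrac12,3).
\]
We have $|R_l|\ge c(1+\tau)^{2-2\beta}$. Write $R_l=|R_l|e^{-i\omega}$. For
$l=0$, \eqref{eq.phase} and the bound $0\le\arg s-\arg(2+i\tau)\le\delta_1$
give $0\le\omega\le\delta_1+\delta_2$. For $l=1$, \eqref{eq.phase} gives
$0\le\omega\le\delta_1+\delta_3$. In both cases $\omega\le0.6$ by
\eqref{eq.delta}, and so
\[
 \re(e^{-i\omega}Z_l)=\cos\omega\,\re Z_l+\sin\omega\,\im Z_l\ge0.82\,\re Z_l .
\]
This proves \eqref{eq.goal} and the proposition. \qed

\subsection{Coercivity of the dissipation (Theorem \ref{thm.Q})}

Let $Y_{lj}$, $|j|\le l$, be real orthonormal spherical harmonics. For a finite
signed measure $\mu$ on the cylinder $\R\times\Sp$, put
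\[
 \hat\mu_{lj}(\tau)=\int e^{i\tau x}Y_{lj}(\sigma)\,\mu(dx,d\sigma),\qquad
 \|\mu\|_{-\beta}^2=\sum_{l,j}\int_\R
 \frac{|\hat\mu_{lj}(\tau)|^2}{(1+l+|\tau|)^{2\beta}}\,d\tau .
\]
This is a norm of the Sobolev space $H^{-\beta}(\R\times\Sp)$, and it is
bounded by a multiple of the total variation. For $h\in\cM$, let $\mu[h]$ be
the image of $|v|^2h(dv)$ under $v\mapsto(\log|v|,\hat v)$.

\begin{lemma}\label{lem.one}
For all $h\in\cM_0$, one has $\cQ(h)\ge c\,\|\mu[h]\|_{-\beta}^2$.
\end{lemma}

\begin{proof}
Both sides are continuous for the norm $\int(1+|v|^2)\,d|h|$. Compactly
supported measures are dense in $\cM_0$ for this norm: truncate, then correct
the five moments with fixed compactly supported measures. So we may assume
that $h$ has compact support.

Insert \eqref{eq.mellin} into \eqref{eq.Q} and use \eqref{eq.lambda}. Fubini's
theorem applies by \eqref{eq.rect}, \eqref{eq.stir} and the gradient bound for
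$e_{s,l}$, since $\sum_l(2l+1)\int(1+l+|\tau|)^{1-2\beta}d\tau<\infty$. We
obtain
\[
 \cQ(h)=\frac{C_p}{2\pi}\sum_{l\ge0}(2l+1)\int_\R
 (k_l\lambda_lH_l)(\varsigma+i\tau)\,d\tau ,
\]
where
\[
 H_l(s)=\iint|v|^{s+\gamma}|y|^{p-s}P_l(\hat v\cdot\hat y)\,h(dv)h(dy).
\]
Each $H_l$ is holomorphic and bounded for $0\le\re s\le2$. Let $s_0=2-\gamma$.
On the line $\re s=s_0$, both exponents in $H_l$ have real part $2$. By the
addition theorem,
\begin{equation}\label{eq.H}
 (2l+1)H_l(s_0+i\tau)=4\pi\sum_j\big|\widehat{\mu[h]}_{lj}(\tau)\big|^2\ge0 .
\end{equation}

We move the contour to this line, separately for each $l$. In the strip
$s_0\le\re s\le\varsigma$, the only possible pole of $k_l$ is a simple pole at
$s_0$. It occurs in three cases.
\begin{itemize}
\item If $l=0$, it is cancelled by $H_0(s_0)=(\int|v|^2dh)^2=0$.
\item If $l=1$ and $\gamma=1$, it is cancelled by $\lambda_1(1)=0$.
\item If $l=2$, the residue of $k_2$ is
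$2\Gamma(\frac\gamma2)/(\Gamma(\beta)\Gamma(\frac72))>0$. Moreover
$H_2(s_0)\ge0$ by \eqref{eq.H}, and
$\lambda_2(s_0)=\int_0^1(r^\gamma-P_2(r))\Pi(r)\,dr\ge0$.
\end{itemize}
In the last case, the integral over $\re s=\varsigma$ equals the principal
value over $\re s=s_0$ plus $\pi$ times the residue of $k_2\lambda_2H_2$,
which is non-negative. Taking real parts, we find
\[
 \cQ(h)\ge\frac{C_p}{2\pi}\sum_{l\ge0}(2l+1)\int_\R
 \re[k_l\lambda_l](s_0+i\tau)\,H_l(s_0+i\tau)\,d\tau .
\]
Proposition \ref{prop.symbol} and \eqref{eq.H} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.Q}]
Non-negativity follows from Lemma \ref{lem.one}. Under dilations, $\cQ(h)$ is
homogeneous of degree $4$ and $\|h\|^2$ of degree $4-\gamma$. We may therefore
assume that $w_1=0$ and that $w_2=e$ is a fixed unit vector. By Lemma
\ref{lem.one}, it is enough to show that
\begin{equation}\label{eq.two}
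 \|h\|\le C\big(\|\mu[h]\|_{-\beta}+\|\mu[h^e]\|_{-\beta}\big).
\end{equation}
Choose a smooth function $\zeta=\zeta(|v|)$ that equals $1$ for $|v|\le\frac14$
and $0$ for $|v|\ge\frac12$. Then $\|h\|\le\|(1-\zeta)h\|+\|\zeta h\|$.

For the first term, use \eqref{eq.mellin} with $\varsigma=p/2=2-\gamma/2$,
together with \eqref{eq.stir} and the addition theorem. This gives
\[
 \|(1-\zeta)h\|\le
 C\,\big\|e^{-\gamma x/2}\big(1-\zeta(e^x)\big)\mu[h]\big\|_{-\beta}
 \le C\,\|\mu[h]\|_{-\beta},
\]
since the multiplier and all its derivatives are bounded on $\R$.

For the second term, let $\eta=\zeta h$. Because $\eta$ is supported in the
unit ball, the derivatives of $\hat\eta$ of order at most two are bounded by
$C\|\eta\|_{H^{-\beta}(\R^3)}$ on $\{|\xi|\le1\}$. Splitting the Fourier
integral for $\|\eta\|^2$ at $|\xi|=1$, we get
$\|\eta\|\le C\|\eta\|_{H^{-\beta}(\R^3)}$. The map
$v\mapsto(\log|v-e|,(v-e)/|v-e|)$ is a diffeomorphism on a neighborhood of the
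support of $\zeta$, and the function $\zeta(|v|)|v-e|^{-2}$ is smooth with
compact support. Local Sobolev norms are invariant under diffeomorphisms, so
$\|\eta\|_{H^{-\beta}(\R^3)}\le C\|\mu[h^e]\|_{-\beta}$. This proves
\eqref{eq.two}.
\end{proof}

\subsection{Proof of contraction (Theorem \ref{thm.main} and Corollary \ref{cor})}

\begin{proof}[Proof of Theorem \ref{thm.main}]
By Proposition \ref{prop.id} and Theorem \ref{thm.Q},
\[
 \frac d{dt}\|h_t\|^2
 =-\iint\big[\cQ(h_t^{w_1})+\cQ(h_t^{w_2})\big]m_t(dw_1)m_t(dw_2)
 \le-c_0\Lambda(m_t)\|h_t\|^2 .
\]
Since $\Lambda(m_t)\ge\frac14(\Lambda(f_t)+\Lambda(g_t))$, Gronwall's lemma
gives the claim with $\kappa=c_0/8$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Existence was recalled in Section \ref{sct.prelim}, and uniqueness is the case
$f_0=g_0$ of the theorem. For (2), take $g_t=M_T$. For (3), note that
$|\Lambda(f)-\Lambda(M_T)|\le2W_1(f,M_T)^\gamma$ and that $\cD$ is bounded on
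$\cP_T$. By (2) and \eqref{eq.W1}, there is $t_0(\gamma,b,T)$ such that every
solution in $\cP_T$ has $\Lambda(f_t)\ge\frac12\Lambda(M_T)$ for $t\ge t_0$.
Now apply the theorem.
\end{proof}

\subsection{Inverse power laws (Proposition \ref{prop.ipl})}\label{sct.ipl}

The notation of this subsection is local. Let $\nu=2/n\in(0,\frac12)$, so that
$2-\gamma=1+2\nu$. We recall the definition of the kernel, see
\citet[Chapter II]{Cer}. If $\varrho$ is the reduced impact parameter, then
$b(\cos\theta)\sin\theta\,|d\theta|$ is a constant multiple of $d(\varrho^2)$,
and
\[
 \phi:=\frac{\pi-\theta}2=\int_0^{z_0}\frac{dz}{\sqrt{1-z^2-(z/\varrho)^n}},
\]
where $z_0$ is the positive zero of the radicand. Use
$q=z_0^2/(1-z_0^2)\in(0,\infty)$ as the parameter, and let
$D=q(1-z^2)+1-z^n$. Then
\[
 \varrho^2=q(1+q)^{\nu-1},\qquad
 \phi=\sqrt q\int_0^1\frac{dz}{\sqrt D},\qquad
 \phi'=\frac K{2\sqrt q},\qquad K=\int_0^1\frac{1-z^n}{D^{3/2}}\,dz ,
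\]
where the prime denotes $d/dq$. The angle $\phi$ increases from $0$ to
$\pi/2$. By \eqref{eq.Pi}, $\Pi$ is a constant multiple of $\Pi_1+\Pi_2$, where
\[
 \Pi_1(\sin\phi)=\frac{(\varrho^2)'}{\phi'}\tan\phi\,\sin^{2\nu}\phi,\qquad
 \Pi_2(\cos\phi)=\frac{(\varrho^2)'}{\phi'}\cot\phi\,\cos^{2\nu}\phi .
\]
We show that the first expression is non-decreasing in $q$ and the second is
non-increasing. Set
\[
 A=\frac q{1+q},\quad B=\frac{\nu q}{1+\nu q},\quad
 U=q(\log\tan\phi)'=\frac{2q\phi'}{\sin2\phi},\quad
 V=q\big(\log[(1+q)K]\big)' .
\]
Since $(\varrho^2)'=(1+q)^{\nu-2}(1+\nu q)$, taking logarithmic derivatives
shows that it suffices to prove
\begin{align}
 \tfrac12-(1-\nu)A+B-V+U&\ge0,\label{eq.i}\\
 U(1+2\nu\sin^2\phi)+(1-\nu)A+V&\ge\tfrac12+B.\label{eq.ii}
\end{align}
We use the auxiliary function
\[
 X=\frac{q(1-z^2)}D=\frac q{q+g},\qquad g=\frac{1-z^n}{1-z^2}.
\]
On $(0,1)$, $g$ increases from $1$ to $1/\nu$. So $X$ decreases in $z$, and
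$B\le X\le A$.

\emph{Step 1: bounds on $V$.} We claim that
\begin{equation}\label{eq.V}
 -\tfrac12A\,[\nu+(1-\nu)A]\le V\le B .
\end{equation}
Integrating the $z$-derivative of $z(1-z^n)D^{-1/2}$ over $(0,1)$ gives
\[
 \nu(1+q)K=\int_0^1z^nD^{-1/2}\,[1+\nu+(1-\nu)X]\,dz .
\]
Since $qD'=XD$ and $qX'=X(1-X)$, the number $V$ is the average of
\[
 \ell=-\frac X2+\frac{(1-\nu)X(1-X)}{1+\nu+(1-\nu)X}
\]
with the last integrand as weight. The denominator in $\ell$ is at most $2$.
Hence $\ell\ge-\frac12X[\nu+(1-\nu)X]$, and the lower bound in \eqref{eq.V}
follows from $X\le A$.

For the upper bound, observe that $\ell\,[1+\nu+(1-\nu)X]\le X/2$. Also
$D^{-1/2}$ increases in $z$ while $X$ decreases. By Chebyshev's integral
inequality,
\[
 V\le\frac12\,\frac{\int_0^1Xz^nD^{-1/2}dz}{\int_0^1z^nD^{-1/2}dz}
 \le\frac12\int_0^1X\,(n+1)z^n\,dz .
\]
With $x=-n\log z$ we have $1/g\le\nu x/(1-e^{-x})\le\nu(1+x)$. The mean of $x$
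under $(n+1)z^ndz$ is less than $1$, and $X$ is a concave increasing function
of $1/g$. Jensen's inequality gives $V\le\nu q/(1+2\nu q)\le B$.

\emph{Step 2: bounds on $U$.} We claim that, with $s=\sqrt B$,
\begin{equation}\label{eq.U}
 U\ge\tfrac12,\qquad\sin^2\phi\ge A,\qquad
 U(1+2\nu\sin^2\phi)\ge\tfrac12(1+2\nu)\,s(1+s).
\end{equation}
Substitute $z=\sin\alpha$ and put $S=\sqrt X$. Then
\[
 \phi=\int_0^{\pi/2}S\,d\alpha,\qquad
 2q\phi'=\int_0^{\pi/2}(S-S^3)\,d\alpha .
\]
We compare $S$ with $S_0=\sqrt{q_0/(q_0+\cos^{-2}\alpha)}$, where
$q_0=\tan^2\phi$. Direct integration gives $\int S_0\,d\alpha=\phi$ and
$\int(S_0-S_0^3)\,d\alpha=\frac12\sin2\phi$. Now $S>S_0$ exactly when
$1-z^n<q/q_0$. As $S-S_0$ has integral zero, it changes sign exactly once, from
negative to positive, and $q<q_0$. The latter means $\sin^2\phi>A$. Since
$S^2+SS_0+S_0^2$ decreases in $\alpha$, we also get
$\int(S^3-S_0^3)\,d\alpha\le0$. This is the inequality $U\ge\frac12$.

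Next, $S\ge s$ gives $2q\phi'\ge s(1+s)\vartheta$, where
$\vartheta=\frac\pi2-\phi$. Hence
\begin{align*}
 U(1+2\nu\sin^2\phi)
 &\ge\tfrac12s(1+s)\,\vartheta\,[\tan\vartheta+(1+2\nu)\cot\vartheta]\\
 &\ge\tfrac12(1+2\nu)\,s(1+s)\,\vartheta\,[\tfrac12\tan\vartheta+\cot\vartheta].
\end{align*}
Finally $\vartheta[\frac12\tan\vartheta+\cot\vartheta]\ge1$, because
$\arctan x\ge2x/(2+x^2)$ for $x\ge0$.

\emph{Step 3: conclusion.} Inequality \eqref{eq.i} follows from $V\le B$,
$U\ge\frac12$ and $A\le1$. By \eqref{eq.V}, inequality \eqref{eq.ii} follows
from
\[
 \Delta:=2U(1+2\nu\sin^2\phi)+(1-2\nu)A+(1-\nu)A(1-A)-1-2B\ge0 .
\]

Suppose first that $B\le\frac14$. Then $1-A\ge3\nu/(1+3\nu)$ and
$B\le\frac14(1+3\nu)A$. The first two bounds in \eqref{eq.U} give
\[
 \Delta\ge A\,[1+(1-\nu)(1-A)]-2B
 \ge A\,\frac{1+6\nu-15\nu^2}{2(1+3\nu)}\ge0 .
\]

Suppose now that $B\ge\frac14$, and put $\bar A=1-A$. The third bound in
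\eqref{eq.U} gives
\[
 \Delta\ge(1-2\nu)s(1-s)+2\nu(2s-1)-\bar A\,[(1-\nu)\bar A-\nu].
\]
Here $s\ge\frac12$, so $\bar A\le1-s^2\le3s(1-s)$. Also
$\bar A\le3\nu/(1+3\nu)$, which implies
\[
 (1-\nu)\bar A-\nu\le\frac{2\nu(1-3\nu)}{1+3\nu}\le\frac{1-2\nu}3 .
\]
Hence $\Delta\ge2\nu(2s-1)\ge0$. Thus $\Pi_1$ and $\Pi_2$ are non-decreasing,
and $b$ is admissible. \qed

\end{document}
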